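\documentclass[english]{amsart}
\usepackage{babel}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand\sF{{\mathcal F}}
\newcommand\sG{{\mathcal G}}
\newcommand\sI{{\mathcal I}}
\newcommand\sJ{{\mathcal J}}
\newcommand\sO{{\mathcal O}}
\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\DeclareMathOperator{\rk}{rk}

\title{Kodaira dimension of subvarieties: an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

This note returns to the main theorem of Peternell's paper \cite[3.2]{Pe06}. Let $A$ be a submanifold of a complex projective manifold $X$, with normal bundle $N_A$. Suppose that some symmetric power of $N_A$ is generically spanned and that $\det N_A$ is big; both conditions hold when $N_A$ is ample. The theorem says that $X$ is uniruled unless $A$ is of general type. It sharpens the conclusion $\kappa(X)=-\infty$ of \cite{PSS99}. We prove it in full generality and by elementary means (Theorem \ref{main}).

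Peternell's deduction is short, because the difficulty lies in the result he quotes from \cite{BDPP13}: a projective manifold which is not uniruled has pseudo-effective canonical bundle. That result combines two theorems. One is the duality between pseudo-effective divisors and movable curves, which needs Fujita approximation, Morse inequalities and an orthogonality estimate. The other is the criterion of Miyaoka and Mori \cite{MM86}, which needs bend-and-break in characteristic $p$. Guo and Xie \cite{GX26} recently proved the second theorem in characteristic $0$, by intersection theory on weighted jet spaces over a curve; they still use the duality to find the curve. The proofs which extend to K\"ahler manifolds use foliations \cite{Ou25}, or disc functionals and Gromov compactness \cite{LSWZ26}.

Our argument uses neither of the two theorems, and no $K_X$-negative curve is constructed along the way. We write down determinants which are jet differentials of weight $e^2$ with values in $\sO_X(2e)$ and which test whether a power series is rational. If $X$ is not uniruled, the Nullstellensatz shows that they make the first Chern class of a slightly twisted jet bundle effective. This class is proportional to $K_X$ plus a small multiple of the hyperplane class. Apart from the Nullstellensatz, the tools are linear algebra and a count of monomials. The whole proof is in Sections 2--4.

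The closest earlier work is \cite{GX26}, which suggested the use of jets. The idea of playing the divergence of the harmonic series against the degrees of the equations of $X$ is found there, as is the mechanism in the second half of Lemma \ref{pade}. The jet bundles and the harmonic sum in their Chern classes go back to Green--Griffiths \cite{GG80} and Demailly \cite{De11}. Our determinants are the Hankel determinants of Kronecker's rationality criterion \cite{Kr81}, written as Wronskians; for Wronskians as twisted jet differentials see \cite{Br17}. The passage from $X$ to $A$ follows \cite{PSS99} and \cite{Pe06}. What is new, as far as we know, is the proof of Proposition \ref{psef}.

The last section is a supplement. There the same method gives Peternell's description of the rational quotient \cite[3.7]{Pe06}, with a necessary correction to the definition of a big bundle and without his assumptions on the indeterminacy locus.

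\section{Preliminaries}

\noindent{\bf (2.1).} Manifolds are connected and defined over $\bC$. A divisor class $L$ is {\it pseudo-effective} if it lies in the closure of the effective cone. Equivalently, for $H$ ample, $mL+H$ has an effective multiple for every $m>0$. A coherent sheaf is {\it generically spanned} if its global sections generate it on a dense open set; torsion sheaves are included. As in \cite{PSS99}, a vector bundle $E$ is {\it $\bQ$-effective} if $S^lE$ is generically spanned for some $l>0$.

We call a coherent sheaf {\it good} if it has a finite filtration with generically spanned quotients. Quotients and extensions of good sheaves are good. {\it The first Chern class of a good sheaf is effective} (possibly zero). Indeed, a generically spanned sheaf contains a trivial subsheaf with torsion quotient, and $c_1$ of a torsion sheaf is effective.

\medskip
\noindent{\bf (2.2).} Let $X$ be a smooth variety of dimension $n>0$ and fix $k\geq1$. Let $U\subset X$ be an affine open set with \'etale coordinates $z_1,\dots,z_n$. For a germ $\gamma:(\bC,0)\to U$, let $a_{ij}$ be the coefficient of $t^j$ in $z_i(\gamma(t))$, where $1\leq j\leq k$. The point $\gamma(0)$ and the $a_{ij}$ identify the space of $k$-jets of germs with $U\times\bC^{nk}$. We give $a_{ij}$ {\it degree} $1$ and {\it weight} $j$. By Taylor's formula, for $g\in\sO(U)$ the coefficient of $t^j$ in $g(\gamma(t))$ is a polynomial of weight $j$ over $\sO(U)$, of the form
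$$ \sum_i \frac{\partial g}{\partial z_i}\,a_{ij}+(\text{terms of degree}\geq2). $$
This applies in particular to changes of coordinates. Hence the polynomials of weight $m$ form a vector bundle $E_m$ on $X$, the bundle of {\it jet differentials}. The monomials of degree $\geq l$ span a subbundle $F^lE_m$, and
$$ F^lE_m/F^{l+1}E_m=\bigoplus_{\sum l_j=l,\ \sum jl_j=m} S^{l_1}\Omega^1_X\otimes\dots\otimes S^{l_k}\Omega^1_X. \eqno(1) $$
We put $E_m=0$ for $m<0$.

\medskip
\noindent{\bf (2.3).} Each summand in (1) has $c_1/\rk=\frac ln K_X$. So if $\lambda_m$ denotes the mean degree of the monomials of weight $m$, then
$$ \frac{c_1(E_m)}{\rk E_m}=\frac{\lambda_m}{n}K_X. $$
We claim that
$$ \lim_{m\to\infty}\frac{\lambda_m}{m}=\frac{h_k}{k},\qquad\text{where } h_k=1+\frac12+\dots+\frac1k. \eqno(2) $$
For a monomial $\prod a_{ij}^{u_{ij}}$ of weight $m$, write $ju_{ij}=k!\,q_{ij}+\rho_{ij}$ with $0\leq\rho_{ij}<k!$. Among the monomials with given remainders, $(q_{ij})$ runs through all tuples of non-negative integers with a fixed sum. By symmetry all $q_{ij}$ have the same mean. Thus the means of the $nk$ numbers $ju_{ij}$ differ by less than $k!$, and they add up to $m$. So $u_{ij}$ has mean $m/(nkj)+O(1)$, and summation over $i$ and $j$ gives (2).

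\section{A criterion for pseudo-effectivity}

Throughout this section $X\subset\bP^r$ is a projective manifold of dimension $n>0$ with hyperplane class $H$. We choose homogeneous coordinates $s_0,\dots,s_r$ with $s_0\not\equiv0$ on $X$. We also choose $\delta\geq1$ such that $X\cap\{s_0\neq0\}\subset\bC^r$ is defined by equations of degree $\leq\delta$, and we put $c=r\delta$.

\begin{setup}\label{wronski}
Let $1\leq\nu\leq r$ and $1\leq e\leq k/2$. Given a germ $\gamma$ in $X$, trivialize $\sO_X(1)$ near $\gamma(0)$. Let $\Delta_{\nu,e}(\gamma)$ be the determinant, in the monomial bases, of the linear map
$$ \bC[t]_{<e}\oplus\bC[t]_{<e}\longrightarrow\bC[t]/(t^{2e}),\qquad (P,Q)\longmapsto Q\cdot s_\nu(\gamma)-P\cdot s_0(\gamma). $$
The matrix entry in the row of $t^i$ and in either column of $t^j$ has weight $i-j$. So $\Delta_{\nu,e}$ has weight $\binom{2e}{2}-2\binom e2=e^2$. A change of trivialization multiplies the map by a unit $u(\gamma(t))$, and multiplication by this unit on $\bC[t]/(t^{2e})$ has determinant $u(\gamma(0))^{2e}$. Therefore
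$$ \Delta_{\nu,e}\in H^0\bigl(X,E_{e^2}(2e)\bigr). $$
\end{setup}

\begin{lemma}\label{pade}
Let $d\geq1$, and let $x\in X\cap\{s_0\neq0\}$ be a point through which $X$ contains no rational curve of degree $\leq rd$. Let $\gamma$ be a germ with $\gamma(0)=x$ such that $\Delta_{\nu,e}(\gamma)=0$ for all $\nu$ and all $d\leq e\leq cd$. Then $\gamma$ is constant modulo $t^{cd+1}$.
\end{lemma}

\begin{proof}
Fix $\nu$ and put $\varphi_\nu=(s_\nu/s_0)\circ\gamma$. For $d\leq e\leq cd$ there are polynomials $P_e,Q_e$ of degree $<e$, not both zero, with
$$ Q_e\varphi_\nu\equiv P_e \pmod{t^{2e}}. $$
Necessarily $Q_e\neq0$. For $e<cd$ the polynomial $P_eQ_{e+1}-P_{e+1}Q_e$ has degree $<2e$ and is divisible by $t^{2e}$, so it is zero. Hence $R_\nu=P_e/Q_e$ does not depend on $e$. Taking $e=d$ shows that $R_\nu$ is a quotient of polynomials of degree $<d$. Taking $e=cd$ shows that $\varphi_\nu-R_\nu$ vanishes at $0$ to order at least $2cd-(cd-1)=cd+1$.

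Put $R=(R_1,\dots,R_r)$ and let $Q$ be the product of the $r$ denominators of degree $<d$. Then $Q$ and all $QR_\nu$ are polynomials of degree $<rd$. If $\Phi$ is one of the chosen equations of $X$, then $Q^\delta\Phi(R)$ is a polynomial of degree $<cd$. It is divisible by $t^{cd+1}$, because $\Phi(\varphi_1,\dots,\varphi_r)=0$. So $\Phi(R)=0$, and $R$ defines a morphism $\bP^1\to X$ of degree $<rd$ with $R(0)=x$. By the assumption on $x$ it is constant.
\end{proof}

We now exploit the fact that the weight of $\Delta_{\nu,e}$ is quadratic in $e$, while its twist is linear.

\begin{proposition}\label{psef}
If $X$ is not uniruled, then $K_X$ is pseudo-effective.
\end{proposition}

\begin{proof}
Fix $d\geq1$ and use jets of order $k=2cd$. The non-constant morphisms $\bP^1\to X$ of degree $\leq rd$ form finitely many algebraic families, and none of these dominates $X$. So their images all miss some non-empty affine open set $U\subset X\cap\{s_0\neq0\}$, which we may take with \'etale coordinates.

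Let $J\subset\sO(U)[a_{ij}]$ be the ideal generated by the $\Delta_{\nu,e}$ with $d\leq e\leq cd$. By Lemma \ref{pade}, the variables $a_{ij}$ with $j\leq cd$ vanish on the zero set of $J$. By the Nullstellensatz there is a number $b$ such that every product of $b$ of these variables lies in $J$. A monomial of weight $m$ has at most $m/d$ factors $a_{ij}$ with $j>cd$. Hence
$$ \text{every monomial of weight $m$ and degree $\geq b+m/d$ lies in $J$.} \eqno(3) $$

We show by induction on $m$ that
$$ E_m(2l)\ \text{ is good for every integer }\ l\geq b+m/d. \eqno(4) $$
For $m<0$ there is nothing to prove. For $m\geq0$ let $\sJ_m$ be the image of the map
$$ \bigoplus_{\nu}\ \bigoplus_{d\leq e\leq cd}E_{m-e^2}(-2e)\longrightarrow E_m $$
given by multiplication with the $\Delta_{\nu,e}$. Over $U$ it is the part of weight $m$ of $J$. We check that the three quotients of the filtration
$$ 0\ \subset\ \sJ_m\ \subset\ \sJ_m+F^lE_m\ \subset\ E_m $$
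are good after twisting by $\sO_X(2l)$.

The first becomes a quotient of a sum of sheaves $E_{m-e^2}(2(l-e))$. These are good by induction, since $e\geq d$ gives $l-e\geq b+(m-e^2)/d$. The second vanishes on $U$ by (3), so it is a torsion sheaf. The third is a quotient of $E_m/F^lE_m$, which by (1) is filtered by quotients of bundles $(\Omega^1_X)^{\otimes l'}$ with $l'<l$. These are spanned after the twist, because the forms $s_\mu ds_\nu-s_\nu ds_\mu$ span $\Omega^1_X(2)$. This proves (4).

Take $l=b+\lceil m/d\rceil$. By (2.1) and (2.3), the class $\frac{\lambda_m}{n}K_X+2lH$ has an effective multiple. Divide by $m$ and let $m\to\infty$. By (2), the class $\frac{h_k}{nk}K_X+\frac2dH$ is pseudo-effective. Since $k=2cd$, this says that
$$ K_X+\frac{4nc}{h_{2cd}}\,H $$
is pseudo-effective. Now let $d\to\infty$. The numbers $n$ and $c$ are fixed, and the harmonic series diverges.
\end{proof}

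\section{The uniruledness theorem}

From now on $A$ denotes a closed submanifold of positive dimension in a projective manifold $X$, and $N_A$ its normal bundle. The next lemma is \cite[3.1]{Pe06}; we include a full proof.

\begin{lemma}\label{restrict}
If $N_A$ is $\bQ$-effective, then pseudo-effective line bundles on $X$ have pseudo-effective restriction to $A$.
\end{lemma}

\begin{proof}
Let $S^lN_A$ be generically spanned, and let $M$ be a line bundle on $X$ with a section $s\neq0$. If $s$ vanishes to order exactly $q\geq0$ along $A$, its class modulo $\sI_A^{q+1}$ is a non-zero section of $S^qN_A^*\otimes M|_A$. The $l$-th power of this section is a non-zero map
$$ S^{ql}N_A\longrightarrow M^{\otimes l}|_A. $$
Its source is a quotient of $S^q(S^lN_A)$, hence generically spanned. So $M^{\otimes l}|_A$ has a non-zero section. For $L$ pseudo-effective and $H$ ample, apply this to an effective multiple $M$ of $mL+H$, for each $m>0$.
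\end{proof}

\begin{theorem}\label{main}
Let $A\subset X$ be a submanifold which is not of general type. Suppose that $N_A$ is $\bQ$-effective and has big determinant. Then $X$ is uniruled.
\end{theorem}

\begin{proof}
Otherwise $K_X|_A$ is pseudo-effective, by Proposition \ref{psef} and Lemma \ref{restrict}. Then $K_A=K_X|_A+\det N_A$ is big, so $A$ is of general type.
\end{proof}

\begin{corollary}
In a projective manifold which is not uniruled, every submanifold with ample normal bundle is of general type.
\end{corollary}

\section{The rational quotient}

The proof of Proposition \ref{psef} also applies to jets tangent to a subsheaf of $T_X$, as introduced in \cite{De97}. This gives the following case of a theorem of Campana--Peternell \cite{CPe11} and Campana--P\u aun \cite{CPa19}, without any theory of foliations.

\begin{proposition}\label{directed}
If $X$ is not uniruled, then $-c_1(V)$ is pseudo-effective for every saturated subsheaf $V\subset T_X$.
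\end{proposition}

\begin{proof}
We may assume that $v=\rk V>0$. Let $X'$ be the open set where $V$ is a subbundle. Its complement has codimension $\geq2$, so $X'$ and $X$ have the same divisor classes and the same effective classes. Locally on $X'$, order the coordinates so that $dz_1,\dots,dz_v$ form a frame of $V^*$. The germs tangent to $V$ are then the solutions of a system
$$ z_i'=\sum_{\mu\leq v}g_{i\mu}(\gamma)\,z_\mu'\qquad(i>v) $$
with regular functions $g_{i\mu}$. The $a_{\mu j}$ with $\mu\leq v$ can be chosen freely. Comparing coefficients expresses each remaining $a_{ij}$ as a polynomial of weight $j$ in these, with linear part $\sum_\mu g_{i\mu}a_{\mu j}$. So (2.2) and (2.3) hold on $X'$ for jets tangent to $V$, with $V^*$, $v$, $-c_1(V)$ in place of $\Omega^1_X$, $n$, $K_X$. The $\Delta_{\nu,e}$ restrict to these jets, Lemma \ref{pade} holds for all germs, and $V^*(2)$ is a quotient of $\Omega^1_{X'}(2)$. The proof of Proposition \ref{psef} now applies word for word, with $U\subset X'$.
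\end{proof}

\begin{setup}\label{quotient}
Let $f:X\dashrightarrow W$ be the rational quotient \cite[IV.5]{Ko96}, with $W$ a projective manifold of dimension $p$. It restricts to a proper morphism $X_0\to W_0$ of dense Zariski open sets, with rationally connected general fiber. By \cite{GHS03}, $W$ is not uniruled, so $K_W$ is pseudo-effective by Proposition \ref{psef}. Choose a birational morphism $\pi:\hat X\to X$ from a projective manifold such that $\hat f=f\circ\pi$ is a morphism. Following \cite[3.5]{Pe06}, we obtain a pseudo-effective line bundle
$$ \sF=(\pi_*\hat f^*K_W)^{**}\subset\Omega^p_X. $$

We also quote one fact on slopes. Let $\alpha\in N_1(A)_\bR$ be non-negative on effective divisors. For a vector bundle $E$ on $A$, let $\mu_{\max}(E)$ be the supremum of $c_1(\sG)\cdot\alpha/\rk\sG$ over all non-zero subsheaves $\sG\subset E$. This supremum is attained, and $\mu_{\max}(E\otimes E')=\mu_{\max}(E)+\mu_{\max}(E')$ \cite[\S\S2 and 4]{GKP16}.
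\end{setup}

\begin{theorem}\label{dominate}
Let $A\subset X$ be a submanifold which is not of general type. Suppose that $N_A$ is $\bQ$-effective and that all its non-zero torsion free quotients have big determinant. Then:
\begin{enumerate}
\item $\sF|_A$ is pseudo-effective, and the natural map $\sF|_A\to\Omega^p_A$ is injective.
\item $A$ meets $X_0$ and dominates $W$. In particular $\dim A\geq\dim W$.
\item $f|_A$ factors through the rational quotient $A\dashrightarrow B$ of $A$. In particular $\dim B\geq\dim W$, and $\dim A>\dim W$ if $A$ is uniruled.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We first find a class $\alpha\neq0$, non-negative on effective divisors, with $\mu_{\max}(\Omega^1_A)\leq0$. It suffices to test saturated subsheaves $\sG\subset\Omega^1_A$.

If $A$ is uniruled, let $\alpha$ be the class of a free rational curve. A general deformation of the curve avoids any given set of codimension $2$ \cite[II.3.7]{Ko96}. Along it $T_A$ is nef and $\sG$ is a subbundle of $\Omega^1_A$, so $c_1(\sG)\cdot\alpha\leq0$. If $A$ is not uniruled, we use that $K_A$ is not in the interior of the effective cone, and choose $\alpha$ with $K_A\cdot\alpha\leq0$. Let $V\subset T_A$ be the annihilator of $\sG$. Then $c_1(\sG)=K_A+c_1(V)$, and Proposition \ref{directed} gives $c_1(\sG)\cdot\alpha\leq0$.

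Big divisors are positive on $\alpha$, so the hypothesis on quotients gives $\mu_{\max}(N_A^*)<0$. By Lemma \ref{restrict}, $\sF|_A$ is pseudo-effective, so it is non-negative on $\alpha$.

We now use the filtration from Peternell's proof. Let $q\geq0$ be the vanishing order of $\sF\to\Omega^p_X$ along $A$. The leading term is a non-zero map
$$ \sF|_A\longrightarrow S^qN_A^*\otimes\Omega^p_X|_A. $$
The conormal sequence filters the target with quotients $S^qN_A^*\otimes\bigwedge^iN_A^*\otimes\Omega_A^{p-i}$. Such a quotient is a direct summand of $(N_A^*)^{\otimes(q+i)}\otimes(\Omega^1_A)^{\otimes(p-i)}$. If $q+i>0$, this bundle has $\mu_{\max}<0$ and receives no non-zero map from $\sF|_A$. Hence $q=0$ and $\sF|_A\to\Omega^p_A$ is non-zero.

(2) Choose $x\in A$ where this map does not vanish, and let the $p$-form $\omega$ generate $\sF$ near $x$. On a dense open set $\omega$ is decomposable and $\ker\omega=\ker df$. Since $\omega(x)\neq0$, by continuity $\ker\omega$ is an integrable subbundle of corank $p$ near $x$. It is transverse to $A$ at $x$. So a small analytic neighborhood of $x$ is a union of connected local leaves, each of which meets $A$.

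Let $\Lambda$ be such a leaf which meets $X_0$. Then $\Lambda\cap X_0$ is connected and dense in $\Lambda$, and $f$ is constant on it. The fibers of $X_0\to W_0$ are compact, so all of $\Lambda$ lies in one fiber, and this fiber meets $A$. Thus $f(A\cap X_0)$ contains the image of a non-empty analytic open subset of $X_0$, and is Zariski dense in $W$.

(3) A very general point of $W$ lies on no rational curve. By (2), the image of a very general fiber of $A\dashrightarrow B$ contains such a point. This fiber is rationally connected, so $f$ contracts it.
\end{proof}

\begin{remark}
The hypothesis in \cite[3.7]{Pe06} is that $N_A$ is $\bQ$-effective and big, and the definition of a big bundle in \cite[(2.3)]{Pe06} mentions only quotients of rank $1$. The proof given there uses quotients of arbitrary rank, and so does Theorem \ref{dominate}. The following example shows that rank $1$ is not enough. This point does not affect Theorem \ref{main}.
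\end{remark}

\begin{example}
Let $G$ be the quaternion group of order $8$ and $\epsilon$ its central involution. By \cite{Be99}, $G$ acts freely on a smooth intersection $T\subset\bP^7$ of four quadrics. We have $K_T=0$, $H^1(\sO_T)=0$, and $\sO_T(1)$ generates ${\rm Pic}(T)$. Let two generators of $G$ act on the Fermat octic $Y\subset\bP^5$ by sending $(x_0:\dots:x_5)$ to
$$ (x_0:x_1:-x_2:x_3:ix_4:-ix_5)\quad\text{and}\quad(x_0:x_1:x_2:-x_3:-x_5:x_4). $$
Then $\epsilon$ fixes the surface $Z=Y\cap\{x_4=x_5=0\}$ pointwise and acts by $-1$ on $N_{Z/Y}=\sO_Z(1)^{\oplus2}$. Put
$$ A=(T\times Z)/G\ \subset\ W=(T\times Y)/G,\qquad N'=N_{A/W}. $$
The fivefold $A$ is not of general type, and the sevenfold $W$ is not uniruled.

The involution $\epsilon$ acts trivially on $S^4N_{Z/Y}=\sO_Z(4)^{\oplus5}$, and sections of this bundle take arbitrary values on the four points of a general orbit. Averaging over $G$ shows that $S^4N'$ is generically spanned.

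A non-zero map from $N'$ to a line bundle lifts to an equivariant map ${\rm pr}_2^*N_{Z/Y}\to\sO_T(u)\boxtimes M$ on $T\times Z$. So $u\geq0$ and $M(-1)$ is effective. If $u=0$, the map descends to $Z$, and $\epsilon$ acts on $M$ by $-1$. This is impossible, since $\epsilon$ is a commutator and $G$ fixes the points of $Z$ with $x_2=x_3=0$. Hence $u>0$ and the line bundle is big.

Finally let $X\to W$ be the $\bP^1$-bundle which compactifies a sufficiently ample line bundle $L$, and embed $A$ in the zero section. Then $N_A=N'\oplus L|_A$ is $\bQ$-effective, its determinant is ample, and all its torsion free quotients of rank $1$ have big determinant. But the rational quotient of $X$ is $W$, and $\dim W>\dim A$.
\end{example}

\end{document}
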